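\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}

\title{Formation of delta shocks in planar pressureless gas dynamics:\\ a sharp Gevrey threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of the two-dimensional pressureless Euler equations with data of Gevrey class $2$ continue past a nondegenerate first collapse as a smooth curve of sticky matter, a Zel'dovich pancake. The index $2$ is sharp. For generic velocities, and for all potential velocities with such a collapse, this continuation fails to exist for a residual set of densities in $C^\infty$ and in every Gevrey class of index larger than $2$.
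\end{abstract}

\section*{Introduction}

This paper is about what happens just after a smooth solution of the pressureless Euler system
\begin{equation}\label{euler}
\p_t\rho+\Div(\rho u)=0,\qquad \p_t(\rho u)+\Div(\rho u\otimes u)=0,\qquad x\in\RR^2,
\end{equation}
has become singular.

System~\eqref{euler} describes particles that fly freely until they meet, and then stick together with conservation of mass and momentum. Since Zel'dovich~\cite{Z,SZ} it has served as a model for the formation of structure in cosmology. Starting from smooth data, the density first blows up at a point. This point is expected to open into a short curve that carries mass and grows by accretion. Such a curve is called a delta shock, or a pancake.

In dimension one the Cauchy problem is well understood~\cite{ERS,BG,HW}. In higher dimensions, Sever~\cite{Sev} obtained weak solutions, which need not be sticky. Bressan and Nguyen~\cite{BN} gave configurations of countably many point masses for which sticky solutions do not exist or are not unique. Bianchini and Daneri~\cite{BD} proved existence for data that are generic in a weak topology, but for those data no collision takes place. Among piecewise smooth solutions, Riemann problems have been solved~\cite{ShZ,LZY}, and the jump conditions along a curved delta shock have been derived and studied~\cite{LZY,Ryk,AR}. These works leave open the basic question: \emph{does a pancake actually emerge from smooth data?} For ordinary shocks this is the development problem, solved for instance in~\cite{Leb,YZ,BDSV}. To our knowledge, for~\eqref{euler} neither existence nor nonexistence was known outside situations that reduce to one dimension.

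The answer depends on the regularity of the data, and we find the exact threshold. Assume that the first collapse is nondegenerate. If the data are of Gevrey class $2$, in particular if they are analytic near the point of collapse, a smooth pancake exists and yields a sticky weak solution (Theorem~\ref{T.exist}). If instead the density is generic in $C^\infty$, or in a Gevrey class of index larger than $2$, there is no smooth pancake on any time interval (Theorem~\ref{T.non}). The second statement needs one condition on the velocity. It holds generically, and it is automatic for the potential velocities used in cosmology. Solutions with rough concentration sets are not excluded by our results.

The strategy comes from the work of Duch\^ene and Rodrigues~\cite{DR} on shocks of scalar balance laws. Since all characteristics enter such a shock, they extend the two smooth sides beyond it, evolve them separately, and only afterwards determine the front along which to glue them. They also estimate all nearby variable-coefficient linear equations, instead of a single linearization. The decoupling is available for~\eqref{euler}. The two sides $(\rho_\pm,u_\pm)$ are the outer branches of the free flow, and they are known before the front is. What changes is the equation of the front, which in~\cite{DR} is a first-order transport equation. Here the front has inertia. Let $X(t,s)$ and $M(t,s)$ be the position and the mass of its particle labelled $s$, and let $w_\pm=u_\pm-\p_tX$. Then, with $a\times b=a_1b_2-a_2b_1$,
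\begin{equation}\label{front}
M\,\p_t^2X=\rho_-\,w_-\,(w_-\times\p_sX)-\rho_+\,w_+\,(w_+\times\p_sX).
\end{equation}
The matrix acting on $\p_sX$ has eigenvalues $\pm\sqrt{\rho_+\rho_-}\;w_-\times w_+$. When they are not zero, \eqref{front} is a pair of heat equations in which $s$ plays the role of time and $t$ that of space. Prescribing the past of the front is thus a sideways heat problem, for which Gevrey class $2$ is the classical threshold.

We claim no novelty for this linear mechanism. Rykov~\cite{Ryk} noticed that the system on the front is degenerate, and growth rates proportional to the square root of the wavenumber are familiar from formal analyses of thin shells~\cite{Ott,DWN}. The work lies in the nonlinear problem, and in the fact that the pancake is born with zero mass in a region where $\rho_\pm$ are unbounded. For existence we reduce to a Fuchsian system, in the spirit of~\cite{BaG}, and use its triangular structure as in the Leray--Ohya theory~\cite{LO}. For nonexistence we use the decoupling again. A small ripple of density placed ahead of the front reaches it unchanged, and acts on~\eqref{front} as a forcing term. A parabolic Carleman estimate, of the type found in~\cite{SS} but singular at the birth of the front, shows that a smooth front can neither anticipate the ripple nor amplify it much. A test against an adjoint mode, as in the Lax--Mizohata argument~\cite{Lax,Miz}, shows that it must do one or the other.

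In Section~\ref{s.exist} we define pancakes and state the existence theorem, which is proved in Sections~\ref{s.rim} and~\ref{s.fixed}. Nonexistence is stated in Section~\ref{s.non} and proved in Sections~\ref{s.linear} and~\ref{s.proof}. Section~\ref{s.comments} discusses the scope of the results.

\section{Formation of pancakes}

\subsection{Formation from Gevrey data}\label{s.exist}

A function is of class $G^\alpha$ if on compact sets $|D^jf|\le C^{j+1}j!^\alpha$ for all $j$. For $\alpha\ge1$ this class is stable under products, differentiation and composition, and the implicit function theorem holds in it~\cite{Kom}.

Let $\rho_0$ be smooth, bounded and positive, and let $u_0\in C_c^\infty(\RR^2;\RR^2)$. Free flight and its Jacobian are
\[
\Phi_t(y)=y+t\,u_0(y),\qquad J(t,y)=\det D\Phi_t(y).
\]
Throughout we assume that the first collapse is nondegenerate, in the following sense.
\begin{itemize}
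\item[(H)] There are $t_*>0$ and $y_*$ such that $J>0$ on $[0,t_*]\times\RR^2$ except at $(t_*,y_*)$, and $-1/t_*$ is a simple eigenvalue of $Du_0(y_*)$. If $-1/T(y)$ is the nearby eigenvalue of $Du_0(y)$, then $D^2T(y_*)$ is positive definite.
\end{itemize}
Let $e(y)$ be a smooth unit eigenvector for $-1/T(y)$ and let $\lambda(y)$ be the other eigenvalue. Near $(t_*,y_*)$,
\begin{equation}\label{jac}
J=(1+t\lambda)\,\frac{T-t}{T},\qquad 1+t\lambda>0 .
\end{equation}
Since $\nabla T(y_*)=0$, the set $\Gamma=\{e\cdot\nabla T=0\}$ is near $y_*$ a smooth curve transverse to $e$. We call it the \emph{rim}. We parametrize it by $\gamma(s)$, with $\gamma(0)=y_*$ and $e\times\gamma'>0$, and we introduce the following functions of $s$, evaluated at $\gamma(s)$:
\[
f=\gamma',\qquad t_0=T,\qquad \beta=1+t_0\lambda,\qquad K=\tfrac12D^2T(e,e),\qquad Q=\frac{e\times D^2u_0(e,e)}{e\times f}.
\]
Note that $t_0'(0)=0$, $t_0''(0)>0$ and $K>0$.

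In a pancake, the particles that end up in the same point of the front fill a curve $\sigma\mapsto Y(\sigma,s)$ of the initial plane. This curve is swallowed from its middle outwards. We choose the parameter $\sigma$ so that the particles $Y(\pm\sigma,s)$ are absorbed at a time $t_b(s)+\sigma^2$. Conservation of mass and momentum means that the cluster sits at the center of mass of the free flights of its constituents. This leads to the following form of the jump conditions, which is essentially that of~\cite{Ryk,AR}.

\begin{Definition}\label{D}
A \emph{regular pancake} consists of a $C^\infty$ diffeomorphism $Y$ from a neighborhood of $(0,0)$ to a neighborhood of $y_*=Y(0,0)$, and a smooth function $t_b$ with $t_b(0)=t_*$, such that
\begin{equation}\label{P}
\int_{-\sigma}^{\sigma}\Big(\Phi_t(Y(\sigma',s))-\Phi_t(Y(\sigma,s))\Big)\,m(\sigma',s)\,d\sigma'=0,
\qquad t=t_b(s)+\sigma^2,
\end{equation}
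for all small $(\sigma,s)$, where $m=\rho_0(Y)\,|\det DY|$.
\end{Definition}

The mass, velocity and position of the cluster $s$ at time $t=t_b(s)+\sigma^2$ are
\[
M=\int_{-\sigma}^\sigma m\,d\sigma',\qquad V=\frac1M\int_{-\sigma}^\sigma u_0(Y)\,m\,d\sigma',\qquad X=\Phi_t(Y(\sigma,s)).
\]
Let $\xi_t(y)$ be the position at time $t$ of the particle $y$. It is $\Phi_t(y)$ until the particle is absorbed, and the position of its cluster afterwards.

\begin{Theorem}\label{T.exist}
Assume \textup{(H)}, and that $\rho_0$ and $u_0$ are of class $G^2$ near $y_*$. Then there is a regular pancake. Moreover, for some $t_1>t_*$,
\[
\rho(t)=(\xi_t)_\#(\rho_0\,dy),\qquad u(t,\xi_t(y))=\p_t\xi_t(y)
\]
defines a distributional solution of~\eqref{euler} on $[0,t_1)\times\RR^2$ with data $(\rho_0,u_0)$, in which particles that meet stay together.
\end{Theorem}

\begin{Remark}
The proof also gives the shape of the pancake. Cluster $s$ is born at time $t_0(s)$, and its mass grows like $(t-t_0(s))^{1/2}$. At time $t>t_*$ the front is a smooth arc of length comparable to $(t-t_*)^{1/2}$.
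\end{Remark}

\subsection{Equations near the rim}\label{s.rim}

Subscripts $\pm$ denote evaluation at $\pm\sigma$, so that $Y_-(\sigma,s)=Y(-\sigma,s)$. Using~\eqref{P} for both signs of $\sigma$, we see that $X$ is even in $\sigma$ and that $MX=\int_{-\sigma}^\sigma\Phi_t(Y)m\,d\sigma'$. Differentiation of this identity gives $\p_\sigma X=2\sigma V$. Hence
\begin{equation}\label{ode}
\begin{gathered}
D\Phi_t(Y_\pm)\,\p_\sigma Y_\pm=2\sigma\,\big(V-u_0(Y_\pm)\big),\\
\p_\sigma M=m_++m_-,\qquad \p_\sigma(MV)=m_+u_0(Y_+)+m_-u_0(Y_-).
\end{gathered}
\end{equation}
Conversely, assume~\eqref{ode}, with $Y_+=Y_-$ and $M=0$ at $\sigma=0$. Then $\Phi_t(Y_+)$ and $\Phi_t(Y_-)$ have the same derivative $2\sigma V$, so they coincide. Calling $X$ their common value, $MX-\int_{-\sigma}^\sigma\Phi_t(Y)m\,d\sigma'$ has zero derivative. Thus~\eqref{P} holds.

At $\sigma=0$ the first equation shows that $t_b(s)=T(Y(0,s))$ and that $\p_\sigma Y$ is parallel to $e$. Multiplying it by the adjugate of $D\Phi_t$ gives $J(t,Y)=O(\sigma^2)$, so $Y(0,s)\in\Gamma$ by~\eqref{jac}. After reparametrizing $s$, and changing $\sigma$ into $-\sigma$ if necessary, we may therefore assume that
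\[
Y(0,s)=\gamma(s),\qquad t_b=t_0,\qquad \det DY>0 .
\]
We call such a solution of~\eqref{P} \emph{normalized}, and we use this word also for solutions of finite regularity. For a normalized solution we can write, with $e,f$ evaluated at $s$,
\begin{equation}\label{ansatz}
Y_\pm=\gamma\pm\sigma a_\pm e+\sigma^2b_\pm f,\qquad M=\sigma\mu,\qquad V=u_0(\gamma)+\sigma v_1e+\sigma^2v_2f .
\end{equation}
Set $p=(a_+,a_-,b_+,b_-)$, $q=(\mu,v_1,v_2)$ and $U=(p,q)$. Define $U_0(s)$ by
\begin{equation}\label{U0}
\begin{gathered}
a_\pm=a:=\Big(\frac{3}{K-t_0t_0'Q/(2\beta)}\Big)^{1/2},\qquad b_\pm=-\frac{t_0Qa^2}{2\beta},\\
\mu=2\rho_0(\gamma)(e\times f)\,a,\qquad v_1=0,\qquad v_2=\frac{Qa^2}{6\beta}.
\end{gathered}
\end{equation}

\begin{Lemma}\label{L.fuchs}
There is $s_0>0$, depending only on $u_0$, such that the following holds for $|s|\le s_0$.

\textup{(i)} For $\sigma$ small and $U$ near $U_0(s)$, system~\eqref{ode} is equivalent to a system
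\begin{equation}\label{fuchs}
\sigma\p_\sigma p=F_1(\sigma,s,U),\qquad \sigma\p_\sigma q=F_2(\sigma,s,U)+\sigma\,G(\sigma,s,U)\,\p_sp .
\end{equation}
The coefficients are smooth, and of class $G^2$ if the data are.

\textup{(ii)} System~\eqref{fuchs} has a unique formal solution $\sum_n U_n(s)\sigma^n$ starting with $U_0$. It depends on $\rho_0$ only through its germ along $\Gamma$. It is invariant under the symmetry that changes $\sigma$ into $-\sigma$, exchanges $+$ and $-$, and changes $v_1$ into $-v_1$.

\textup{(iii)} For a normalized solution of class $C^L$, $L\ge10$, the Taylor expansion of $U$ at $\sigma=0$ agrees with this series up to order $L-5$.
\end{Lemma}

\begin{proof}
In this proof $O(\sigma)$ stands for $\sigma$ times a smooth function of $(\sigma,s,U)$. Since $e\cdot\nabla T=0$ on $\Gamma$, \eqref{jac} gives
\[
J(t,Y_\pm)=\sigma^2\cJ_\pm,\qquad \cJ_\pm=\frac{\beta}{t_0}\,(Ka_\pm^2+t_0'b_\pm-1)+O(\sigma).
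\]
In the basis $(e,f)$ the matrix $Du_0(\gamma)$ is upper triangular, with diagonal entries $-1/t_0$ and $\lambda$. Therefore
\begin{equation}\label{uexp}
u_0(Y_\pm)-u_0(\gamma)=\mp\sigma\Big(\frac{a_\pm}{t_0}+O(\sigma)\Big)e+\sigma^2\big(\omega_\pm+O(\sigma)\big)f,
\qquad \omega_\pm=\tfrac12Qa_\pm^2+\lambda b_\pm,
\end{equation}
and in the same basis
\begin{equation}\label{matrix}
D\Phi_t(Y_\pm)=\begin{pmatrix}O(\sigma)&*\\ \pm\sigma\,(t_0Qa_\pm+O(\sigma))&\beta+O(\sigma)\end{pmatrix}.
\end{equation}
We have $\p_\sigma Y_\pm=\pm A_\pm e+\sigma B_\pm f$, where $A_\pm=(1+\sigma\p_\sigma)a_\pm$ and $B_\pm=(2+\sigma\p_\sigma)b_\pm$. Solve the first equation of~\eqref{ode} for $A_\pm$ by Cramer's rule, and then use its second row for $B_\pm$. This gives
\begin{equation}\label{AB}
\cJ_\pm A_\pm=\frac{2\beta}{t_0}\,(a_\pm\pm t_0v_1)+O(\sigma),\qquad
\big(\beta+O(\sigma)\big)B_\pm=-\big(t_0Qa_\pm+O(\sigma)\big)A_\pm+O(\sigma).
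\end{equation}
Where $\cJ_\pm\ne0$, this is the first half of~\eqref{fuchs}. It follows that
\[
m_\pm=\pm\rho_0(Y_\pm)\,\p_\sigma Y_\pm\times\p_sY_\pm=\rho_0(\gamma)(e\times f)A_\pm+O(\sigma)+O(\sigma)\,\p_sp .
\]
By~\eqref{uexp}, the remaining equations of~\eqref{ode} read
\begin{equation}\label{muv}
\begin{aligned}
(1+\sigma\p_\sigma)\mu&=m_++m_-,\\
(2+\sigma\p_\sigma)(\mu v_1)&=m_-\big(a_-/t_0+O(\sigma)\big)-m_+\big(a_+/t_0+O(\sigma)\big),\\
(3+\sigma\p_\sigma)(\mu v_2)&=m_+\big(\omega_++O(\sigma)\big)+m_-\big(\omega_-+O(\sigma)\big).
\end{aligned}
\end{equation}
This is the second half of~\eqref{fuchs}.

At $\sigma=0$, a normalized solution has $a_+=a_->0$, $b_+=b_-$ and, since $V$ is even, $v_1=0$. Then~\eqref{AB} gives $\cJ_\pm=2\beta/t_0>0$, that is $Ka_\pm^2+t_0'b_\pm=3$, together with $2\beta b_\pm=-t_0Qa_\pm^2$. With~\eqref{muv} this yields $U=U_0$. The same computation shows that $F=(F_1,F_2)$ vanishes at $(0,s,U_0(s))$.

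We now compute the spectrum of $D_UF(0,s,U_0(s))$ at $s=0$, where $t_0'=0$. Write $a_\pm=a(1+\alpha_\pm)$ and $t_0v_1=a\eta$. To first order, $A_\pm=a(1-2\alpha_\pm\pm\eta)$, so these three unknowns satisfy the closed linearized system
\[
\sigma\p_\sigma\alpha_\pm=-3\alpha_\pm\pm\eta,\qquad \sigma\p_\sigma\eta=-3\eta+\tfrac12(\alpha_+-\alpha_-).
\]
Its eigenvalues are $-2,-3,-4$. The equations for $\mu$, $b_\pm$ and $v_2$ follow in triangular order, with diagonal entries $-1$, $-2$ and $-3$. Hence the spectrum lies in the open left half-plane for $|s|\le s_0$. It does not depend on $\rho_0$, as one sees by rescaling $\mu$.

At order $n\ge1$, \eqref{fuchs} expresses $(n-D_UF)U_n$ in terms of $U_0,\dots,U_{n-1}$ and their derivatives in $s$. This determines $U_n$. The symmetry in (ii) preserves the system and $U_0$, hence the series. Finally, if $Y\in C^L$ then $U\in C^{L-3}$, and its Taylor coefficients obey the same recursion. This proves (iii).
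\end{proof}

\subsection{The nonlinear problem}\label{s.fixed}

\begin{proof}[Proof of Theorem~\ref{T.exist}]
We solve~\eqref{fuchs}, check that the solution is smooth at the rim, and then glue it to the free flow.

\emph{Step 1: Gevrey norms.} For functions of $s\in[-s_0,s_0]$ set
\[
\|h\|_r=\sup_{j\ge0}\frac{r^{2j}}{j!^2}\|\p_s^jh\|_\infty,
\]
and let $[h]_r$ be the same supremum over $j\ge1$. Since $\sum_i\binom ji^{-1}\le3$, we have $\|hh'\|_r\le3\|h\|_r\|h'\|_r$.

Composition does not shrink $r$. Indeed, let $|D^nH|\le CC_0^nn!^2$ and $[h]_r\le\eta$. The Fa\`a di Bruno formula gives
\[
\frac{|\p_s^jH(h)|}{j!}\le Cr^{-2j}\sum_{n=1}^j(C_0\eta)^n\,n!\sum_{\substack{j_1+\dots+j_n=j\\ j_i\ge1}}j_1!\cdots j_n!\,.
\]
The inner sum is at most $4^{n-1}(j-n+1)!$, by induction from $\sum_{i=1}^{l-1}i!(l-i)!\le4(l-1)!$. Also $n!(j-n+1)!\le j!$. Hence $\|H(h)\|_r\le C$ if $8C_0\eta\le1$. Apply this with $h=(s,U)$ to $F_1,F_2,G$ and their derivatives in $U$. We obtain $\eta>0$ and $C_1\ge1$, depending only on the coefficients of~\eqref{fuchs}, with the following property. If $r\le\eta$, then on any convex set of functions $U$ that are uniformly close to $U_0$ and satisfy $[U]_r\le\eta$, the maps $U\mapsto F_i(\sigma,\cdot,U)$ and $U\mapsto G(\sigma,\cdot,U)$ are bounded by $C_1$ and $C_1$-Lipschitz in $\|\cdot\|_r$.

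Given an integer $\kappa\ge1$ and $B,R>0$, let $r(\sigma)=R-B\sqrt\sigma$, and let $\sigma_0$ be such that $r(\sigma_0)\ge R/2$. Put
\[
\tn h=\sup_{0<\sigma\le\sigma_0}\sigma^{-\kappa}\|h(\sigma)\|_{r(\sigma)},\qquad Ih(\sigma)=\int_0^\sigma h(\sigma')\frac{d\sigma'}{\sigma'} .
\]
We claim that
\begin{equation}\label{two}
\tn{Ih}\le\frac{\tn h}{\kappa},\qquad
\tn{I(\sigma H\,\p_sIh)}\le\frac{12}{B^2}\,\tn h\,\sup_\sigma\|H(\sigma)\|_{r(\sigma)} .
\end{equation}
The first bound holds because $r$ decreases. For the second, use $\sigma^{-1/2}d\sigma=-(2/B)\,dr$ to get
\[
|\p_s^{j+1}Ih|\le\frac2B\,\tn h\,\sigma^{\kappa-1/2}\,(j+1)\,j!^2\,r^{-2j-1}.
\]
Multiplication by $H$ preserves a bound of this form, up to the factor $3\|H\|_r$. We conclude with
\[
\int_0^\sigma(\sigma')^{\kappa-1/2}\,r(\sigma')^{-2j-1}d\sigma'\le\frac2B\,\frac{\sigma^\kappa\,r(\sigma)^{-2j}}{j+1}.
\]

\emph{Step 2: the fixed point.} Let $U^\kappa=(p^\kappa,q^\kappa)$ be the formal solution truncated at degree $\kappa$. It is of class $G^2$ and solves~\eqref{fuchs} up to $\sigma^{\kappa+1}$ times a $G^2$ function. We look for $U=U^\kappa+(I\pi,\chi)$, where $(\pi,\chi)$ is a fixed point of
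\begin{align*}
\pi&\longmapsto F_1(U)-\sigma\p_\sigma p^\kappa,\\
\chi&\longmapsto I\big(F_2(U)+\sigma G(U)\p_sp^\kappa-\sigma\p_\sigma q^\kappa\big)+I\big(\sigma G(U)\,\p_sI\pi\big).
\end{align*}
We work on the unit ball for the norm $\tn\pi+4C_1\tn\chi$. If $R$ and then $\sigma_0$ are small, depending on $\kappa$ and $B$, Step~1 applies on this ball. For $\kappa\ge4C_1$ the first component is $\frac14$-Lipschitz. By~\eqref{two}, the second has Lipschitz constant at most $C(\kappa^{-1}+B^{-2})+o(1)$ as $\sigma_0\to0$, where $C$ depends only on $C_1$. The image of $0$ has norm $O(\sigma_0)$. Choosing $\kappa$ and $B$ large, then $R$ small, then $\sigma_0$ small, we obtain a contraction of the ball into itself. Its fixed point solves~\eqref{fuchs}.

\emph{Step 3: smoothness at the rim.} We may assume that $\kappa$ exceeds a bound $C_2$ for $|D_UF|$. Let $l>\kappa$ and $E=U-U^l$. Suppose that $\p_s^jE=O(\sigma^i)$ for all $j$, where $\kappa\le i\le l$. This is true for $i=\kappa$. Then~\eqref{fuchs} gives
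\[
|\sigma\p_\sigma\p_s^jE|\le C_2|\p_s^jE|+C_j'\sum_{j'<j}|\p_s^{j'}E|+O(\sigma^{i+1}).
\]
Since $i>C_2$, Gr\"onwall's lemma from $\sigma=0$ and induction on $j$ give $\p_s^jE=O(\sigma^{i+1})$. Thus $\p_s^jE=O(\sigma^l)$ for all $j$, and by the equation the same holds after applying any power of $\sigma\p_\sigma$. As $l$ is arbitrary, $U$ is smooth up to $\sigma=0$, and its Taylor series is the formal solution.

By the symmetry in Lemma~\ref{L.fuchs}, $Y_+(\sigma,s)$ for $\sigma\ge0$ and $Y_-(-\sigma,s)$ for $\sigma\le0$ join into a $C^\infty$ map $Y$. Since $\det DY(0,0)=a\,e\times f>0$, it is a regular pancake.

\emph{Step 4: gluing.} We show that, for $t$ slightly larger than $t_*$, distinct free particles and clusters occupy distinct positions.

For $t<t_*$, $\Phi_t$ is a proper local diffeomorphism of $\RR^2$, hence injective. So is $\Phi_{t_*}$: if two points had the same image, one of them would be regular, and the inverse function theorem would produce a collision before $t_*$. By compactness, for $t$ close to $t_*$, the equality $\Phi_t(y)=\Phi_t(y')$ with $y\ne y'$ forces both points to be close to $y_*$. Since clusters are at free-flight positions of their end particles, it suffices to work near $y_*$.

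Use coordinates in the basis $(e(0),f(0))$. The level curves of the second component $\Phi_t^2$ are graphs over the first axis, and along them the derivative of $\Phi_t^1$ has the sign of $J$. Since $\cJ_\pm>0$, we have $T(Y)\ge t_0+\sigma^2$, so $J>0$ at free particles. The boundary of the absorbed set consists of the pairs $Y(\pm\sigma,s)$ with $t_0(s)+\sigma^2=t$. At fixed $t$, the second component of $X$ increases with $s$, its derivative being close to $\beta(0)$. Each level curve therefore meets this boundary in at most one pair. Outside the arc joining that pair the curve is free, so $\Phi^1_t$ is increasing there, and $\Phi_t^1$ takes the same value at both ends of the arc. The arc itself is absorbed, since otherwise $\Phi_t^1$ would increase along it. This proves the claim.

Hence $u$ is well defined and particles that meet stay together. The mass equation holds because $\rho(t)$ is transported by the Lipschitz trajectories $t\mapsto\xi_t(y)$. For a test function $\phi$,
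\[
\frac{d}{dt}\int\phi(t,\xi_t)\,u_0\,\rho_0\,dy=\int(\p_t\phi+u\cdot\nabla\phi)(t,\xi_t)\,u_0\,\rho_0\,dy .
\]
In both integrals $u_0$ may be replaced with $u(t,\xi_t)$, because the velocity of a cluster is the mean of $u_0$ over it. This is the momentum equation.
\end{proof}

\section{Nonexistence of pancakes}

\subsection{Nonexistence for generic smooth data}\label{s.non}

We need the front to feel a genuinely two-dimensional flow:
\begin{itemize}
\item[(S)] $Q$ does not vanish identically on any neighborhood of $s=0$.
\end{itemize}
Let $\cX$ be either the Fr\'echet space $C_b^\infty(\RR^2)$ or, for some $\alpha>2$ and $R>0$, the Banach space with norm $\sup_jR^j\,j!^{-\alpha}\|D^jg\|_\infty$.

\begin{Theorem}\label{T.non}
Let $u_0$ satisfy \textup{(H)} and \textup{(S)}. Then the set of $g\in\cX$ such that the data $(\rho_0,u_0)=(e^g,u_0)$ admit a regular pancake is meagre in $\cX$.
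\end{Theorem}

In particular, densities without a regular pancake are found arbitrarily close to the uniform one. Along the way we obtain uniqueness, with no Gevrey assumption.

\begin{Proposition}\label{P.unique}
Assume \textup{(H)}. Two normalized regular pancakes with the same data coincide near $(0,s_1)$, for every small $s_1$ such that $Q(s_1)\ne0$.
\end{Proposition}

\begin{Remark}
Condition \textup{(S)} holds whenever $D^2u_0(y_*)(e,e)\ne0$. Indeed $\nabla T(y_*)=0$ prevents this vector from being a nonzero multiple of $e$. It also holds for every gradient field satisfying \textup{(H)}. In that case $D^2u_0(e,e)=\nabla(-1/T)$, and on $\Gamma\setminus\{y_*\}$ this vector is nonzero and orthogonal to $e$.

Some condition of this kind is needed. If $u_0$ has a fixed direction, the problem splits into independent one-dimensional problems, and then $Q\equiv0$.
\end{Remark}

\subsection{Linear equations}\label{s.linear}

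From now on we use the age $\theta=\sigma^2=t-t_0(s)$ of the cluster as a variable, with $\sigma>0$. Being even in $\sigma$, $X$ is a regular function of $\theta$, and $V=X_\theta$. The derivative in $s$ at fixed $t$ is $\mathsf D=\p_s-t_0'\p_\theta$. Set
\[
w_\pm=u_0(Y_\pm)-V,\qquad \rho_\pm=\frac{\rho_0(Y_\pm)}{J(t,Y_\pm)},\qquad j_\pm=\frac{m_\pm}{2\sigma},\qquad \Delta=w_-\times w_+ .
\]
The matrix $D\Phi_t(Y_\pm)$ maps $\p_\theta Y_\pm$ to $-w_\pm$ and $\mathsf DY_\pm$ to $\mathsf DX$. Thus $j_\pm=\mp\rho_\pm\,w_\pm\times \mathsf DX$, and~\eqref{ode} gives the front equation~\eqref{front}:
\begin{equation}\label{front2}
M_\theta=j_++j_-,\qquad MX_{\theta\theta}=j_+w_++j_-w_-=\cM\,\mathsf DX,
\end{equation}
where $\cM z=\rho_-w_-(w_-\times z)-\rho_+w_+(w_+\times z)$.

By~\eqref{U0} and~\eqref{uexp},
\[
w_\pm=\mp\sigma\Big(\frac a{t_0}+O(\sigma)\Big)e+\sigma^2\Big(\frac{Qa^2}{3\beta}+O(\sigma)\Big)f,\qquad
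\Delta=\sigma^3\Big(\frac{2Qa^3\,e\times f}{3\beta t_0}+O(\sigma)\Big).
\]
Fix $s_1$ with $Q(s_1)\ne0$. Near $(0,s_1)$ we then have
\begin{equation}\label{sizes}
M\simeq\sigma,\qquad |w_\pm|\simeq\sigma,\qquad \rho_\pm\simeq\sigma^{-2},\qquad|\Delta|\simeq\sigma^3 .
\end{equation}
The vectors $h_\pm=\pm\sqrt{\rho_\pm}\,w_\pm$ are the values at $\pm\sigma$ of a single regular function, and $\cM h_\pm=(h_-\times h_+)\,h_\mp$. Let $\mathsf R$ be the matrix with columns $h_++h_-$ and $(h_+-h_-)/\sigma$. Then
\begin{equation}\label{diag}
M^{-1}\cM=\mathsf R\begin{pmatrix}\nu&0\\0&-\nu\end{pmatrix}\mathsf R^{-1},\qquad \nu=\frac{h_-\times h_+}{M},\qquad \det\mathsf R=\frac{2\,h_-\times h_+}{\sigma}.
\end{equation}
By~\eqref{sizes}, $\nu$, $1/\nu$, $\mathsf R$ and $\mathsf R^{-1}$ are regular functions of $(\sigma,s)$ up to $\sigma=0$.

Finally, $(w_--w_+)\times w_\pm=\Delta$. So~\eqref{front2} implies a relation that contains neither the density nor derivatives in $s$:
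\begin{equation}\label{pfaff}
\p_\theta\log M=P\times X_{\theta\theta},\qquad P=\frac{w_--w_+}{\Delta}.
\end{equation}

We compare two normalized solutions $Y$ and $\widetilde Y$, with densities $e^g$ and $e^{g+g'}$, where $g'$ vanishes near $\Gamma$. Tildes mark the quantities attached to $\widetilde Y$. Set
\begin{gather*}
Z=X-\widetilde X,\qquad z=\log\frac M{\widetilde M}-P\times Z_\theta,\qquad
\cE=\frac{|Z_\theta|}\theta+\frac{|Z|}{\theta^2}+|z|,\\
\cF=-\frac1M\sum_\pm\big(1-e^{-g'(\widetilde Y_\pm)}\big)\,\tilde\jmath_\pm\,\widetilde w_\pm .
\end{gather*}
For parameters $\kappa\ge2$ and $\tau\ge0$, define
\[
\psi=\sigma+(s-s_1)^2,\qquad \varphi=-\kappa\log\theta-\tau\psi,\qquad \Lambda=\kappa+\tau\sigma,\qquad \Omega_\eps=\{\theta>0,\ \psi<\eps\}.
\]
All $L^2$ norms are taken with respect to $d\theta\,ds$.

\begin{Proposition}\label{P.carleman}
Let $n>1/s_0$ be an integer, and let $|s_1|<1/n$ with $Q(s_1)\ne0$. There are $\kappa$ and $L\ge 10$, depending only on $u_0,s_1,n$, with the following property. Assume that $Y,\widetilde Y$ are defined on $[-1/n,1/n]^2$, that the $C^{10}$ norms of $g,Y,\widetilde Y$ are at most $n$, that the $C^L$ norms of $Y,\widetilde Y$ are at most $N$, and that $\|g'\|_{C^L}\le1$. Then for every $\eps$ small enough, depending on $u_0,s_1,n,N$, and every $\tau\ge0$,
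\begin{equation}\label{carl}
\|\Lambda^{1/2}e^\varphi\cE\|_{L^2(\Omega_{3\eps})}\le C\,\|e^\varphi\cF\|_{L^2(\Omega_{4\eps})}+C\,e^{-3\eps\tau},
\end{equation}
where $C$ depends only on $u_0,s_1,n,N,\eps$.
\end{Proposition}

\begin{proof}
We take $L=2\kappa+20$, with $\kappa$ to be chosen. By Lemma~\ref{L.fuchs}, $Y-\widetilde Y=O(\sigma^{L-5})$. Hence $z$, $Z$, and the derivatives of $Z$ in $(\theta,s)$ up to order two, are $O(\theta^{\kappa+4})$. The constants in these bounds depend on $N$, but they will only enter the choice of $\eps$ and the last term of~\eqref{carl}. The constants written below depend only on $u_0,s_1,n$.

\emph{Step 1: the equations for the difference.} We claim that in $\Omega_{4\eps}$
\begin{equation}\label{diff}
|Z_{\theta\theta}-M^{-1}\cM Z_s-\cF|\le C\cE,\qquad |\theta z_\theta|\le C\Big(\frac{|Z_\theta|}\theta+\frac{|Z|}{\theta^2}\Big).
\end{equation}
Let $\delta y=Y_\pm-\widetilde Y_\pm$. Then $Z=D\Phi_t(Y_\pm)\delta y+O(|\delta y|^2)$ and $|\delta y|\le\sigma^4$. Since $J\simeq\sigma^2$, we get $|\delta y|\le C\sigma^{-2}|Z|$. By the second row of~\eqref{matrix}, the component of $\delta y$ along $f$ is at most $C\sigma^{-1}|Z|$. By~\eqref{jac}, $e\cdot\nabla_yJ=O(\sigma)$ at $Y_\pm$. Therefore
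\[
|J(t,Y_\pm)-J(t,\widetilde Y_\pm)|\le C\sigma^{-1}|Z|,\qquad |w_\pm-\widetilde w_\pm|\le C\big(|Z_\theta|+\sigma^{-2}|Z|\big).
\]
Let $\cM'$ be the matrix computed from $\widetilde w_\pm$ and from $e^{g(\widetilde Y_\pm)}/J(t,\widetilde Y_\pm)$. These densities differ from $\rho_\pm$ by a relative error $O(\sigma^{-3}|Z|)$, so by~\eqref{sizes}
\[
|\cM-\cM'|\le C\big(\sigma^{-3}|Z|+\sigma^{-1}|Z_\theta|\big)\le CM\cE .
\]
Subtracting the two equations~\eqref{front2} gives
\[
MZ_{\theta\theta}-\cM\,\mathsf DZ=(\cM-\cM')\,\mathsf D\widetilde X-(M-\widetilde M)\widetilde X_{\theta\theta}+M\cF .
\]
Here $\mathsf D\widetilde X$ and $\widetilde X_{\theta\theta}$ are bounded. Since $|P|\le C/\theta$, we also have $|M-\widetilde M|\le CM\cE$. The first inequality of~\eqref{diff} follows. Next, \eqref{pfaff} gives
\[
z_\theta=(P-\widetilde P)\times\widetilde X_{\theta\theta}-P_\theta\times Z_\theta .
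\]
By~\eqref{sizes}, $|P-\widetilde P|\le C\sigma^{-4}\sum_\pm|w_\pm-\widetilde w_\pm|$. Since $\theta P$ is regular in $(\sigma,s)$, $|P_\theta|\le C\theta^{-2}$. This is the second inequality.

Write $\mathsf R^{-1}Z=(W^+,W^-)$. We have $|\mathsf R_\theta|\le C\sigma^{-1}$, $|\mathsf R_{\theta\theta}|\le C\sigma^{-3}$ and $|\mathsf R_s|\le C$. Thus~\eqref{diag} and~\eqref{diff} yield
\begin{equation}\label{heat}
\big|W^\pm_{\theta\theta}\mp\nu W^\pm_s-(\mathsf R^{-1}\cF)^\pm\big|\le C\cE .
\end{equation}

\emph{Step 2: a scalar estimate.} Let $W$ vanish near $\{\psi=4\eps\}$, and to the order given above at $\theta=0$. We claim that, for $\kappa$ large and $\eps$ small,
\begin{equation}\label{scalar}
\Big\|\Lambda^{1/2}e^\varphi\Big(\frac{|W_\theta|}\theta+\frac{|W|}{\theta^2}\Big)\Big\|\le C\,\big\|e^\varphi(W_{\theta\theta}\mp\nu W_s)\big\|,
\end{equation}
with $C$ independent of $\kappa$ and $\tau$. Let $c=\pm1/\nu$ and $v=e^\varphi W$. The derivatives $\varphi',\varphi''$ of $\varphi$ in $\theta$ do not depend on $s$, and
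\[
\tfrac12\Lambda\le-\theta\varphi'\le\Lambda,\qquad \tfrac14\Lambda\le\theta^2\varphi''\le\Lambda .
\]
We have $e^\varphi(cW_{\theta\theta}-W_s)=\mathcal S+\mathcal A+O(\Lambda\theta^{-2}|v|)$, where
\[
\mathcal S=c\,(v_{\theta\theta}+\varphi'^2v),\qquad \mathcal A=-v_s-2c\varphi'v_\theta .
\]
Integration by parts gives
\[
\langle\mathcal S,\mathcal A\rangle=\int(c^2\varphi')_\theta\,v_\theta^2+(c^2\varphi'^3)_\theta\,v^2+\tfrac12c_s(\varphi'^2v^2-v_\theta^2)+c_\theta\,v_\theta v_s .
\]
In the last term substitute $v_s=-\mathcal A-2c\varphi'v_\theta$. Since $c_s$ is bounded and $|\theta c_\theta|\le C\sigma$ is small, we obtain
\[
\|\mathcal S+\mathcal A\|^2\ge\|\mathcal A\|^2+2\langle\mathcal S,\mathcal A\rangle\ge\frac1C\int\Lambda\theta^{-2}v_\theta^2+\Lambda^3\theta^{-4}v^2 .
\]
For $\kappa$ large this absorbs the remainder $O(\Lambda\theta^{-2}|v|)$. As $e^\varphi W_\theta=v_\theta-\varphi'v$, \eqref{scalar} follows.

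\emph{Step 3: the mass.} A direct computation gives $(\theta\Lambda e^{2\varphi})_\theta\le-\Lambda^2e^{2\varphi}$. Multiply by $z^2$ and integrate in $\theta$ over $\Omega_{3\eps}$. The boundary term has the favorable sign, and we find
\[
\|\Lambda e^\varphi z\|_{L^2(\Omega_{3\eps})}\le2\,\|e^\varphi\theta z_\theta\|_{L^2(\Omega_{3\eps})}.
\]

Now apply~\eqref{scalar} to $W^\pm$ multiplied by a function of $\psi$ that equals $1$ for $\psi\le3\eps$ and vanishes for $\psi$ close to $4\eps$. Apart from $\cF$, the contributions of the region $\psi\ge3\eps$ are $O(e^{-3\eps\tau})$, by the vanishing at $\theta=0$. With~\eqref{heat}, \eqref{diff} and Step~3, we obtain~\eqref{carl} with an additional term $C\|e^\varphi\cE\|_{L^2(\Omega_{3\eps})}$ on the right. Its constant depends only on $u_0,s_1,n$. Since $\Lambda\ge\kappa$, it is absorbed when $\kappa$ is large.
\end{proof}

Letting $\tau\to\infty$ in~\eqref{carl} shows that, for $0<\psi_0\le3\eps$,
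\begin{equation}\label{ucp}
\text{if $\cF=0$ in $\Omega_{\psi_0}$, then $Z=0$ in $\Omega_{\psi_0}$.}
\end{equation}
With $g'=0$, and the bound on $\delta y$ in Step~1, this proves Proposition~\ref{P.unique}.

\subsection{The forced nonlinear problem}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{T.non}]
\emph{Step 1: closed sets.} For each integer $n>1/s_0$, use (S) to choose $s_1$ with $|s_1|<1/n$ and $Q(s_1)\ne0$. Let $\kappa$ and $L$ be given by Proposition~\ref{P.carleman}. Let $S_{n,N}$ be the set of $g\in\cX$ with $\|g\|_{C^{10}}\le n$ for which there is a normalized solution $Y$ on $[-1/n,1/n]^2$ such that
\[
\det DY\ge1/n,\qquad \|Y\|_{C^{10}}\le n,\qquad \|Y\|_{C^{L,1}}\le N .
\]
These sets are closed, by the Arzel\`a--Ascoli theorem. Their union contains every $g$ that admits a regular pancake. It is therefore enough to show that they have empty interior.

Suppose that $g$ is interior to $S_{n,N}$, and let $Y$ be a corresponding solution. Fix $\eps$ small. Set $\theta_1=\eps^2$ and $y_1=Y(\eps,s_1)$, and note that $y_1\notin\Gamma$. Let $\zeta$ be such that
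\[
\zeta^2=i\,\nu(\theta_1,s_1),\qquad \operatorname{Re}\zeta>0 .
\]

\emph{Step 2: the ripple.} If $\cX=C_b^\infty$, take $\alpha=3$ below. Let $\Pi$ be the second-order Taylor polynomial at $y_1$ of $s-s_1$, viewed as a function of $y=Y(\sigma,s)$. Let $\chi\ge0$ be a nonzero function of class $G^{\alpha/2}$, supported in a small ball about the origin. It exists because $\alpha>2$. Fix $\vartheta$ with $1/\alpha<\vartheta<1/2$, and for large $k$ set
\[
g_k(y)=\delta\,\cos\big(k\Pi(y)\big)\,\chi\big(\sqrt k\,(y-y_1)\big),\qquad \delta=\exp(-k^\vartheta).
\]
On bounded sets, Cauchy's estimates give $|D^j\cos(k\Pi)|\le C^{j+1}(k^j+j!)$. The derivatives of the second factor are at most $C^{j+1}k^{j/2}j!^{\alpha/2}$. Since $\sup_j(Ck)^j/j!^\alpha\le\exp(C'k^{1/\alpha})$, the Gevrey norm of $g_k$ is at most $\delta\exp(Ck^{1/\alpha})$. Hence $g_k\to0$ in $\cX$, and $g+g_k\in S_{n,N}$ for large $k$.

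Let $\widetilde Y$ be a corresponding solution. We apply Proposition~\ref{P.carleman} with $g'=g_k$. From now on constants are independent of $k$. We define $\tau$ by
\[
e^{-2\eps\tau}=\delta\,k^{-1/2},
\]
so that $\tau\to\infty$ and $\tau=o(\sqrt k)$.

\emph{Step 3: locating the forcing.} We know that $|Y-\widetilde Y|\le C_N\sigma^{L-5}$, and that $Y$ is bi-Lipschitz near $(0,s_1)$. For $\eps$ small and $k$ large, it follows that in $\Omega_{4\eps}$ only the sign $+$ contributes to $\cF$, and that $\cF$ is supported within distance $\eps/10$ of $(\sigma,s)=(\eps,s_1)$. There $\psi\ge0.9\,\eps$ and $|\cF|\le C\delta$.

On the square $\mathcal Q=\{|\sigma-\eps|,\,|s-s_1|\le\eps/4\}$ we have $\psi\le1.5\,\eps$. So~\eqref{carl} gives
\[
\|Z\|_{L^2(\mathcal Q)}\le C\big(\delta e^{0.6\,\eps\tau}+e^{-1.5\,\eps\tau}\big)\le C\delta^{1/2}.
\]
By interpolation with the $C^L$ bounds, $Z$ and $Y_+-\widetilde Y_+$ are $O(\delta^c)$ in $C^1(\mathcal Q)$ for some $c>0$. This is smaller than every power of $1/k$.

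Introduce the variables $\Theta=\sqrt k\,(\theta-\theta_1)$ and $S=\sqrt k\,(s-s_1)$. We conclude that $\cF$ is supported in a bounded set of the $(\Theta,S)$ plane. On that set
\[
k\Pi(\widetilde Y_+)=k(s-s_1)+o(1),
\]
and $\tilde\jmath_+\widetilde w_+/M$ converges to the value of $j_+w_+/M$ at $(\theta_1,s_1)$. The first component of $\mathsf R^{-1}w_+$ is $1/(2\sqrt{\rho_+})$, which is not zero. Hence, uniformly,
\begin{equation}\label{forcing}
(\mathsf R^{-1}\cF)^+=\delta\,\Big(c_0\cos(\sqrt k\,S)\,\chi_1(\Theta,S)+o(1)\Big),\qquad c_0\ne0,
\end{equation}
where $\chi_1$ is $\chi$ composed with a fixed invertible linear map. If the support of $\chi$ was chosen small enough, then $|S|\le1/2$ and $|\zeta\Theta|\le1$ on the supports of $\cF$ and $\chi_1$.

\emph{Step 4: the front neither anticipates nor amplifies.} By~\eqref{ucp}, $Z$ vanishes for $\psi<\eps-Ck^{-1/2}$. So there is $\Theta_0$ such that $W^+=0$ when $|S|\le1$ and $\Theta\le-\Theta_0$. Consider
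\[
\Sigma=\{|S|\le1,\ \Theta\ge-\Theta_0,\ \sigma\le2\eps\}\subset\Omega_{3\eps},\qquad E=\exp\big(-\tfrac14\Theta\operatorname{Re}\zeta\big).
\]
Let $\varphi_1=\varphi(\theta_1,s_1)$. Since $\tau=o(\sqrt k)$, we have $E\le Ce^{\varphi-\varphi_1}$ on $\Sigma$. Moreover $\Lambda\ge\tau\eps/2$ on $\Sigma$. The support of $\cF$ has area $O(1/k)$, so $\|e^{\varphi-\varphi_1}\cF\|\le C\delta k^{-1/2}$. By the choice of $\tau$, \eqref{carl} gives
\[
\|E\,\cE\|_{L^2(\Sigma)}\le C\,\tau^{-1/2}\,\delta\,k^{-1/2}.
\]
Since $W^+$ vanishes on the lower edge of $\Sigma$, integrating $(E^2)_\theta\,|W^+|^2$ by parts yields
\begin{equation}\label{bound}
\sqrt k\,\|EW^+\|_{L^2(\Sigma)}\le C\,\|EW^+_\theta\|_{L^2(\Sigma)}\le C\,\|E\,\cE\|_{L^2(\Sigma)}\le C\,\tau^{-1/2}\,\delta\,k^{-1/2}.
\end{equation}

\emph{Step 5: an adjoint mode.} Let
\[
\Psi=\chi_2(S)\,\chi_3(\sigma)\,\exp\big(-ik(s-s_1)-\zeta\Theta\big).
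\]
Here $\chi_2\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$, and $\chi_3$ is smooth, equals $1$ for $\sigma\le1.5\,\eps$ and vanishes for $\sigma$ near $2\eps$. On $\Sigma$ we have $|\zeta^2-i\nu|\le Ck^{-1/2}(1+|\Theta|)$. Therefore
\[
|\Psi|\le CE^2,\qquad |\Psi_{\theta\theta}+(\nu\Psi)_s|\le C\sqrt k\,E^2 .
\]
Multiply the equation~\eqref{heat} for $W^+$ by $\Psi$, and integrate by parts over $\Sigma$. There are no boundary terms. Using $\|E\|_{L^2(\Sigma)}\le Ck^{-1/2}$ and~\eqref{bound}, we get
\[
\Big|\int_\Sigma(\mathsf R^{-1}\cF)^+\,\Psi\Big|\le C\int_\Sigma\big(\sqrt k\,|W^+|+\cE\big)E^2\le C\,\tau^{-1/2}\,\frac\delta k .
\]
On the other hand, by~\eqref{forcing} and the Riemann--Lebesgue lemma,
\[
\frac k\delta\int_\Sigma(\mathsf R^{-1}\cF)^+\,\Psi\ \longrightarrow\ \frac{c_0}2\int\chi_1(\Theta,S)\,e^{-\zeta\Theta}\,d\Theta\,dS .
\]
The last integral has positive real part, since $\chi_1\ge0$ and $|\zeta\Theta|\le1$ on its support. As $\tau\to\infty$, this is a contradiction.
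\end{proof}

\section{Further comments}\label{s.comments}

The comparison with~\cite{DR} shows what the decoupling does and does not provide. In both problems the two sides are unaffected by the front. For a scalar shock, the front is then transported by an averaged velocity, and it is as regular as the data. For a pancake, the front keeps the momentum of the matter it has absorbed. Its velocity need not lie on the segment joining $u_-$ and $u_+$, and $\Delta$ measures the deviation from that line. Formula~\eqref{U0} shows that a deviation is present from birth as soon as $Q\ne0$, and this is what turns the front equation into a sideways heat problem.

Theorem~\ref{T.non} concerns fronts that are smooth up to the rim in the sense of Definition~\ref{D}. This is the class in which Theorem~\ref{T.exist} produces solutions. We do not know whether generic smooth data have sticky solutions of some other kind. By our result, such solutions could not be regular pancakes, however short the time interval.

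Two other questions are not settled here. We have kept the velocity fixed and varied the density. We expect the same conclusion for a fixed density and a generic velocity, but we have not proved it. In three dimensions the front is a surface, and the heat operators above act along only one of its tangent directions. The Carleman estimate of Section~\ref{s.linear} does not apply as it stands.

\end{document}
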